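\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Gab}{G^{\mathrm{ab}}}
\allowdisplaybreaks

\title{The threshold exponent in the random Hall--Paige problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when three random subsets of size $m$ of a group $G$ of order $n$ can be partitioned into solutions of $xyz=1$. It is necessary that the product of all their elements is trivial in the abelianization of $G$. M\"uyesser and Pokrovskiy proved that this condition is almost surely sufficient for densities $m/n\ge n^{-1/10^{105}}$. We show that it is sufficient as soon as $m\ge\sqrt n\,e^{80\sqrt{\log n}}$. It is not sufficient when $\log^2n\le m\le\sqrt{n/2}$, so the threshold is $m=n^{1/2+o(1)}$ in every finite group.

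Furthermore, we show that the conclusion survives any change of up to $m^2/n^{1+o(1)}$ elements that respects the necessary condition, and we estimate the number of partitions. The proof combines an exact second moment computation for compounded systems of equations with a contraction estimate for a signed matching polynomial.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two basic questions can be asked about a configuration in a large random structure: when does a first copy appear, and when can the whole structure be split into copies?

For solutions of linear equations in random sets of integers, the first question was answered by Ru\'e, Spiegel and Zumalac\'arregui~\cite{RSZ}. For example, solutions of $x+y=z$ appear in a random subset of $\{1,\dots,n\}$ once it has about $n^{1/3}$ elements. Their method is to glue copies of the system along common variables, and to read off the moments of the number of solutions from the ranks of the resulting \emph{compounded systems}. In this paper we apply that idea to the second question, where the number of variables is as large as the sets themselves.

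Let $G$ be a group of order $n$, with abelianization $\Gab$. A \emph{triple of size $m$} consists of three subsets $X,Y,Z\subseteq G$ with $m$ elements each. A \emph{transversal} of the triple is a family of $m$ solutions of
\[
xyz=1,\qquad x\in X,\ y\in Y,\ z\in Z,
\]
that uses every element of each of the three sets exactly once. Equivalently, it is a bijection $\varphi\colon X\to Y$ such that $x\mapsto x\varphi(x)$ is a bijection onto $Z^{-1}$. Multiplying the $m$ equations shows that a transversal can only exist if
\begin{equation}\label{eq:HP}
\prod_{x\in X}x\prod_{y\in Y}y\prod_{z\in Z}z=1\quad\text{in }\Gab .
\end{equation}
We call~\eqref{eq:HP} the \emph{Hall--Paige condition}. The Hall--Paige conjecture, now a theorem, says that it is sufficient when $X=Y=Z=G$.

The problem we consider is to find how sparse a random triple can be while~\eqref{eq:HP} remains the only obstruction. M\"uyesser and Pokrovskiy~\cite{MP} showed that density $n^{-1/10^{105}}$ is enough, and to our knowledge no better bound has appeared. On the other side, a typical element lies in about $m^2/n$ solutions, so the density cannot go below $n^{-1/2}$. We prove that the second exponent is the correct one.

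Throughout, logarithms are natural, asymptotic statements refer to $n\to\infty$ and are uniform in $G$ and $m$, and
\[
\omega=e^{160\sqrt{\log n}}=n^{o(1)} .
\]

\begin{theorem}\label{thm:threshold}
Let $G$ be a group of order $n$ and let $m\le n/4$. Choose $(X,Y,Z)$ uniformly among the triples of size $m$ that satisfy the Hall--Paige condition. Then the probability that it has a transversal
\begin{itemize}
\item[(i)] tends to $0$ if $\log^2n\le m\le\sqrt{n/2}$ (the 0-statement),
\item[(ii)] tends to $1$ if $m\ge\sqrt{\omega n}$ (the 1-statement).
\end{itemize}
\end{theorem}

The 0-statement is elementary. The 1-statement follows from a robust result in the form introduced in~\cite{MP}. Define the \emph{distance} between two triples as $|X\triangle X'|+|Y\triangle Y'|+|Z\triangle Z'|$.

\begin{theorem}\label{thm:robust}
Let $G$ be a group of sufficiently large order $n$, let $\sqrt{\omega n}\le m\le n$, and let $R_1,R_2,R_3$ be independent uniformly random $m$-subsets of $G$. With probability at least $1-n^{-2}$, every triple that lies within distance $m^2/(\omega n)$ of $(R_1,R_2,R_3)$ and satisfies the Hall--Paige condition has a transversal.
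\end{theorem}

The distance allowed is the typical number of solutions through an element, divided by $\omega$. It cannot be much larger, since deleting one variable from each solution through a given element leaves that element in no solution. We also count the transversals in the sparse range.

\begin{theorem}\label{thm:count}
If $\sqrt{\omega n}\le m\le ne^{-20\sqrt{\log n}}$, then with probability tending to $1$ the random triple of Theorem~\ref{thm:threshold} has
\[
\frac{m!^2}{n^m}\,e^{o(m)}=\left((1+o(1))\frac{m^2}{e^2n}\right)^m
\]
transversals.
\end{theorem}

These results determine the exponent of the threshold but not its exact order: a factor $e^{O(\sqrt{\log n})}$ remains between the two parts of Theorem~\ref{thm:threshold}.

Let us describe the argument. A transversal is a solution of one of the systems $x_iy_{\sigma(i)}z_{\pi(i)}=1$, $1\le i\le m$, where $\sigma,\pi$ are permutations. Compound two such systems along all of their variables. If $G$ is abelian, the result has rank $2m$ minus its number of connected components, so the second moment can be written down exactly. It is too large to be used directly, because pairs of transversals with common solutions inflate it by a factor of roughly $e^{n/m}$.

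We therefore split the count by means of characters. The part responsible for the large variance, the \emph{major arcs}, is bounded from below deterministically, using only degrees and eigenvalues. The second moment is applied to the remainder, the \emph{minor arcs}, where it turns out to be very small.

\subsection*{Outline.} \emph{Section~\ref{sec:state}} discusses earlier work and \emph{Section~\ref{sec:tools}} collects the tools we need. In \emph{Section~\ref{sec:counting}} we split the number of transversals into major and minor arcs. These are estimated in \emph{Section~\ref{sec:major}} and \emph{Section~\ref{sec:minor}} respectively, and combined in \emph{Section~\ref{sec:sparse}}. Theorem~\ref{thm:robust} is proved in \emph{Section~\ref{sec:robust}} and the other two theorems in \emph{Section~\ref{sec:threshold}}. We close with some open questions in \emph{Section~\ref{sec:related}}.

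\section{State of the art}\label{sec:state}

\subsubsection*{The whole group}
The conjecture of Hall and Paige~\cite{HP} was proved by Wilcox~\cite{Wi}, Evans~\cite{Ev} and Bray~\cite{Br} using the classification of finite simple groups. Eberhard, Manners and Mrazovi\'c~\cite{EMM} found an analytic proof for large groups, together with an asymptotic formula for the number of transversals. Our division into major and minor arcs is theirs, and so is the use of generating functions to sum the minor arcs. Their estimates concern the whole group, and we have to replace both of them. Taking $m=n$ in Theorem~\ref{thm:robust} gives another proof of the conjecture for large groups.

\subsubsection*{Random subsets}
In~\cite[Theorem~1.1]{MP} each element belongs to $R_j$ independently with probability $p\ge n^{-1/10^{105}}$, and the distance allowed is $p^{10^{30}}n/(\log n)^{10^{30}}$. That theorem and its variants have settled several old problems on sequenceable groups, subsquares and orthomorphisms~\cite{MP,Mu}. Theorem~\ref{thm:robust} gives the same statement for $p\ge n^{-1/2+o(1)}$ and distance $p^2n^{1-o(1)}$, as we explain at the end of Section~\ref{sec:robust}. Our distance is the larger one whenever $p\le e^{-\sqrt{\log n}}$, while for constant $p$ theirs is larger.

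The proof in~\cite{MP} uses absorbers built from gadgets of bounded size. A first moment computation in the manner of~\cite{RSZ} shows why this is not an option near the threshold. A connected union of two different families of $j$ disjoint solutions on the same $3j$ elements has $j\ge3$, and there are $O_j(n^{j+1})$ such configurations in $G$. A random triple contains $O_j(m^{3j}n^{1-2j})$ of them on average. Hence for $m=o(n^{5/9})$ a transversal almost surely cannot be modified in a bounded number of places at all.

\subsubsection*{Random hypergraphs}
Transversals are perfect matchings of a $3$-uniform hypergraph. For hypergraphs with independent edges, the threshold for a perfect matching was found by Johansson, Kahn and Vu~\cite{JKV}; see also~\cite{FKNP,Ka}. Those proofs delete or sprinkle edges independently. In our model all the randomness lies in the vertices, and there is the additional obstruction~\eqref{eq:HP}.

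\subsubsection*{Partition functions}
Expanding the logarithm of a permanent around the all-ones array is a method developed by Barvinok~\cite{Ba}. Koehler and Leung~\cite{KL} recently studied the zeros of such interpolations for random matrices. Our recursion in Section~\ref{sec:major} is a form of the Kirkwood--Salsburg equations for polymer systems~\cite{GK}. These are usually estimated in a supremum norm, which ignores cancellation and does not suffice here. We estimate them in $\ell^q$ with $q=\sqrt{\log n}$. Recovering perfect matchings from a matching polynomial through a Gamma integral follows Godsil and McKay~\cite{GM}.

\section{Tools}\label{sec:tools}

From now on $n$ is sufficiently large. We write $(m)_j=m(m-1)\cdots(m-j+1)$ and set
\[
q=\sqrt{\log n},\qquad \lambda=e^{-20q},\qquad \eta=\lambda^{1/2},
\]
so that $\omega=\lambda^{-8}$. Note that $\lambda=n^{-o(1)}$, and that $\lambda$ is smaller than any fixed power of $1/\log n$.

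\subsection{Concentration}
If $\xi$ is hypergeometric with mean $\mu$ and $0<\varepsilon\le1$, then
\begin{equation}\label{eq:chernoff}
\PP(|\xi-\mu|\ge\varepsilon\mu)\le2e^{-\varepsilon^2\mu/3};
\end{equation}
see~\cite[Corollary~2.3 and Theorem~2.10]{JLR}. We also use the matrix Bernstein inequality~\cite[Theorem~1.6]{Tr}. Let $N_i$ be independent real $m\times m$ matrices with mean zero and spectral norm $\|N_i\|\le1$. If $\sum_i\E N_iN_i^{T}$ and $\sum_i\E N_i^{T}N_i$ both have norm at most $v$, then for $t\ge0$
\begin{equation}\label{eq:bernstein}
\PP\Big(\Big\|\sum_iN_i\Big\|\ge t\Big)\le2m\exp\Big(-\frac{t^2/2}{v+t/3}\Big).
\end{equation}

\subsection{Operator norms}
Let $\|N\|_r$ be the norm of a matrix $N$ as an operator on $\ell^r$ with counting measure. Thus $\|N\|_1$ is its largest absolute column sum and $\|N\|_\infty$ is its largest absolute row sum. The Riesz--Thorin theorem gives
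\begin{equation}\label{eq:RT}
\|N\|_q\le\|N\|_1^{1/q}\|N\|_\infty^{1-1/q}
\qquad\text{and}\qquad
\|N\|_q\le\|N\|_2^{2/q}\|N\|_\infty^{1-2/q}.
\end{equation}

\subsection{Characters and permutations}
The letter $\chi$ denotes an irreducible character of $G$, and $D_\chi$ its degree. We have $\sum_\chi D_\chi^2=n$ and $\sum_\chi D_\chi\chi(g)=n\mathbf 1[g=1]$. There are $|\Gab|$ \emph{linear} characters, that is, characters of degree one. By Schur's orthogonality relations, matrix entries of inequivalent irreducible representations are orthogonal, and an irreducible unitary representation $\rho$ of degree $D$ satisfies
\begin{equation}\label{eq:schur}
\E_{g\in G}\,\rho(g)_{st}\overline{\rho(g)_{s't'}}=\mathbf 1[s=s',\,t=t']/D.
\end{equation}
Finally, if $c(\sigma)$ is the number of cycles of a uniformly random $\sigma\in S_a$, then $\E\,x^{c(\sigma)}=\binom{x+a-1}{a}$ for all real $x$.

\section{Counting transversals through characters}\label{sec:counting}

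In Sections~\ref{sec:counting} to~\ref{sec:sparse} we assume that
\begin{equation}\label{eq:range}
m\le2\lambda n\qquad\text{and}\qquad d:=m^2/n\ge\lambda^{-5}.
\end{equation}
We put
\[
J=\lfloor\eta m\rfloor\qquad\text{and}\qquad\Delta=100\lambda^{3/4}m .
\]
Observe that $m\ge\sqrt n$, $d\le m$, $J\ge n^{1/3}$ and $\Delta=o(J)$.

Given a triple of size $m$, let $V$ be the disjoint union of copies $V_1,V_2,V_3$ of $X,Y,Z$. An \emph{edge} is any set with one vertex in each of the three classes, and a \emph{matching} is a set of disjoint edges. Let $H$ be the set of edges that solve $xyz=1$. Two vertices lie together in at most one edge of $H$. We give every edge the signed weight
\[
T_e=\frac{\mathbf 1[e\in H]}{d}-\frac1{m^2}=\frac{n\mathbf 1[e\in H]-1}{m^2}.
\]
Write $T^F=\prod_{e\in F}T_e$, and let $M_j$ be the sum of $T^F$ over all matchings $F$ with $j$ edges. Define
\[
\mM(\zeta)=\sum_{j=0}^mM_j\zeta^j
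\qquad\text{and}\qquad
\fS=\sum_{j=0}^{J}\Big(\frac{m^j}{(m)_j}\Big)^2M_j .
\]

For a vector $\bv=(x_1,\dots,x_m,y_1,\dots,y_m,z_1,\dots,z_m)\in G^{3m}$, let
\[
L(\bv)=\E_{\sigma,\pi\in S_m}\prod_{i=1}^mn\mathbf 1[x_iy_{\sigma(i)}z_{\pi(i)}=1].
\]
If $\bv$ lists the elements of a triple, then that triple has exactly $L(\bv)\,m!^2/n^m$ transversals. Expanding each indicator in characters gives $L=\sum_{\bchi}\Lambda_{\bchi}$, where $\bchi=(\chi_1,\dots,\chi_m)$ and
\[
\Lambda_{\bchi}=\E_{\sigma,\pi}\,f_{\bchi}^{\sigma,\pi},
\qquad
f_{\bchi}^{\sigma,\pi}(\bv)=\prod_{i=1}^mD_{\chi_i}\chi_i(x_iy_{\sigma(i)}z_{\pi(i)}).
\]

\begin{definition}
The tuple $\bchi$ is \emph{major} if some linear character occurs in it at least $m-J$ times, and \emph{minor} otherwise. We write $L_{\min}$ for the sum of $\Lambda_{\bchi}$ over all minor tuples.
\end{definition}

\begin{lemma}\label{lem:split}
If $\bv$ lists a triple that satisfies the Hall--Paige condition, then
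\[
L(\bv)=|\Gab|\,\fS+L_{\min}(\bv).
\]
\end{lemma}

\begin{proof}
As $J<m/2$, the linear character in the definition of a major tuple is unique. Fix a linear character $\psi$ and $j\le J$, and write $g_i=x_iy_{\sigma(i)}z_{\pi(i)}$. The tuples in which $\psi$ occurs exactly $m-j$ times contribute
\[
\E_{\sigma,\pi}\sum_{|I|=j}\ \prod_{i\notin I}\psi(g_i)\prod_{i\in I}\big(n\mathbf 1[g_i=1]-\psi(g_i)\big).
\]
We have $n\mathbf 1[g=1]-\psi(g)=\psi(g)\big(n\mathbf 1[g=1]-1\big)$, and $\prod_{i=1}^m\psi(g_i)=1$ by~\eqref{eq:HP}. So the contribution equals
\[
\E_{\sigma,\pi}\sum_{|I|=j}\prod_{i\in I}\big(n\mathbf 1[g_i=1]-1\big).
\]
The pair $(\sigma,\pi)$ describes a uniformly random perfect matching of $V$. This contains a given matching of size $j$ with probability $(m)_j^{-2}$. The last expression is therefore $m^{2j}M_j/(m)_j^2$, and we sum over $j$ and $\psi$.
\end{proof}

\section{Compounded systems and the minor arcs}\label{sec:minor}

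In this section $\bv$ is uniformly distributed on $G^{3m}$. Let $a_\chi$ be the number of times that $\chi$ occurs in $\bchi$, write $\ba=(a_\chi)$, and let $\binom m{\ba}$ be the multinomial coefficient. Define $\theta(D,0)=1$ and, for $a\ge1$,
\[
\theta(D,a)=D^{-a}\,\E_{\sigma,\pi\in S_a}D^{c(\sigma)+c(\pi)+c(\pi\sigma^{-1})}.
\]
The next lemma is the rank computation for two compounded systems, carried out one tuple of characters at a time.

\begin{lemma}\label{lem:compound}
The functions $\Lambda_{\bchi}$ are pairwise orthogonal, and
\[
\E|\Lambda_{\bchi}|^2=\binom m{\ba}^{-2}\prod_\chi\theta(D_\chi,a_\chi).
\]
Moreover, $\theta(D,a)\le D^{-a}\binom{D^{3/2}+a-1}{a}^2$.
\end{lemma}

\begin{proof}
Each variable occurs in exactly one factor of $f_{\bchi}^{\sigma,\pi}$. As a function of that variable, the factor is a linear combination of matrix entries of the corresponding representation. Averaging over $x_1,\dots,x_m$ therefore gives the orthogonality.

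Permuting the $y_i$ and the $z_i$ does not change the law of $\bv$, so
\[
\E|\Lambda_{\bchi}|^2=\E_{\sigma,\pi}\E_{\bv}\,f_{\bchi}^{\mathrm{id},\mathrm{id}}\,\overline{f_{\bchi}^{\sigma,\pi}}.
\]
The inner average vanishes unless $\chi_{\sigma(i)}=\chi_{\pi(i)}=\chi_i$ for all $i$. This event has probability $\binom m{\ba}^{-2}$. Conditionally on it, $\sigma$ and $\pi$ act as independent uniform permutations on each set $\{i:\chi_i=\chi\}$, and the average factorizes over these sets.

It remains to treat one character $\chi=\operatorname{tr}\rho$ of degree $D$, with $\sigma,\pi\in S_a$. Write
\[
\chi(x_iy_iz_i)=\sum_{r_i,s_i,t_i}\rho(x_i)_{r_is_i}\rho(y_i)_{s_it_i}\rho(z_i)_{t_ir_i},
\]
and expand $\chi(x_iy_{\sigma(i)}z_{\pi(i)})$ in the same way with indices $r_i',s_i',t_i'$. By~\eqref{eq:schur}, averaging over the $3a$ variables produces a factor $D^{-3a}$ and imposes
\[
r_i'=r_i=r_{\pi(i)},\qquad s_i'=s_i=s_{\sigma(i)},\qquad t_i'=t_{\sigma(i)}=t_{\pi(i)}.
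\]
These equations have $D^{c(\pi)+c(\sigma)+c(\pi\sigma^{-1})}$ solutions. The degrees in the definition of $f_{\bchi}^{\sigma,\pi}$ contribute $D^{2a}$, and the formula follows.

For the last claim, let $h_1,h_2,h_3$ be $D^{c(\sigma)}$, $D^{c(\pi)}$ and $D^{c(\pi\sigma^{-1})}$. These are pairwise independent and identically distributed. By H\"older's inequality,
\[
\E\,h_1h_2h_3=\E\prod_{i<j}(h_ih_j)^{1/2}\le\prod_{i<j}\big(\E(h_ih_j)^{3/2}\big)^{1/3}=\binom{D^{3/2}+a-1}{a}^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:minor}
We have $\E|L_{\min}|^2\le e^{-\eta m/3}$.
\end{proposition}

\begin{proof}
Put $\kappa=e^{\eta/2}$, $t=e\kappa/m$ and
\[
u_a(D)=t^aa!\,D^{-a}\binom{D^{3/2}+a-1}{a}^2 .
\]
There are $\binom m{\ba}$ tuples with multiplicities $\ba$. In a minor tuple, every linear character occurs at most $m-J-1\le(1-\eta)m$ times. Lemma~\ref{lem:compound} therefore gives
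\begin{equation}\label{eq:gf}
\E|L_{\min}|^2=\frac1{m!}\sum_{\ba\text{ minor}}\prod_\chi a_\chi!\,\theta(D_\chi,a_\chi)
\le\frac{t^{-m}}{m!}\prod_\chi\sum_au_a(D_\chi),
\end{equation}
where the last sum runs over $0\le a\le(1-\eta)m$ if $D_\chi=1$, and over $0\le a\le m$ otherwise. We claim that this sum is at most $\exp(O(D_\chi^2/m))$, with an absolute implied constant. Note that $u_0=1$, and that $t^aa!\le3a(\kappa a/m)^a$ for $a\ge1$.

\emph{Degree $D=1$.} For $1\le a\le m/2$ we have $u_a\le(6a^2/m)\,0.6^{a-1}$, and these terms add up to $O(1/m)$. For $m/2<a\le(1-\eta)m$ we have $\kappa a/m\le e^{-\eta/2}$. These terms add up to at most $3m^2e^{-\eta m/4}=O(1/m)$.

\emph{Degree $D=2$.} The binomial coefficient is at most $(a+2)^2$. Hence for $1\le a\le m$
\[
u_a\le3a(a+2)^4\Big(\frac{\kappa a}{2m}\Big)^a\le\frac{3a^2(a+2)^4}{m}\,0.6^{a-1},
\]
and again the total is $O(1/m)$.

\emph{Degree $D\ge3$.} As $D\le\sqrt n\le m$, for $a\le m$ we have
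\[
t(2\sqrt D+a/D)\le e\kappa/3+o(1)\le0.95 .
\]
Consequently
\[
\frac{u_{a+1}}{u_a}=\frac{t(D^{3/2}+a)^2}{D(a+1)}\le\frac{tD^2+0.95a}{a+1}.
\]
Comparison with the binomial series gives $\sum_au_a\le(1-0.95)^{-tD^2/0.95}$. This proves the claim.

Since $m!\ge(m/e)^m$ and $\sum_\chi D_\chi^2=n$, the right side of~\eqref{eq:gf} is at most $\exp(-\eta m/2+O(n/m))$. Finally, $n/m=m/d=o(\eta m)$.
\end{proof}

\section{Quasirandom triples and the major arcs}\label{sec:major}

This section is deterministic. For vertices $u\ne v$ let
\[
r_v=\sum_{e\ni v}T_e,\qquad B_{uv}=\sum_{e\supseteq\{u,v\}}T_e,\qquad B_{vv}=0 .
\]
Thus $r_v=\deg_H(v)/d-1$. If $u$ and $v$ lie in different classes, then $B_{uv}$ equals $1/d-1/m$ when they share an edge of $H$, and $-1/m$ otherwise. If they lie in the same class, then $B_{uv}=0$.

\begin{definition}
A triple is \emph{quasirandom} if $|r_v|\le\lambda$ for every $v\in V$ and $\|B\|_2\le\lambda$.
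\end{definition}

\begin{proposition}\label{prop:major}
Every quasirandom triple satisfies $\frac12e^{-\Delta}\le\fS\le2e^{\Delta}$.
\end{proposition}

We fix a quasirandom triple for the rest of the section. We shall show that the first $J$ coefficients of $\log\mM$ decay quickly. It will follow that $\fS$ is essentially an average of exponentials of real numbers, and hence positive.

Let $\mU$ be the family of subsets of $V$ with at most $3J$ elements. We need two simple bounds. First, $|T_e|\le\mathbf 1[e\in H]/d+m^{-2}$, so
\begin{equation}\label{eq:abs}
\sum_{e\ni v}|T_e|\le3\qquad\text{for all }v\in V.
\end{equation}
Second, for $u,v$ in different classes, the sum of $|T_e|$ over $e\supseteq\{u,v\}$ is at most $B_{uv}+2/m$. A set $U$ contains at most $|U|^2/3$ such pairs. Hence for $U\in\mU$
\begin{equation}\label{eq:sparse}
\sum_{e:\,|e\cap U|\ge2}|T_e|\le\frac12\langle\mathbf 1_U,B\mathbf 1_U\rangle+\frac{2|U|^2}{3m}\le3\eta|U| .
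\end{equation}

\subsection{A recursion}
For $U\subseteq V$ let $\phi(U)=\sum_F\zeta^{|F|}T^F$, where $F$ runs over the matchings that cover every vertex of $U$. In particular $\phi(\emptyset)=\mM(\zeta)$. For a function $f$ on the subsets of $V$ and an edge $e$, put
\[
\alpha_{U,e}(f)=\sum_{S\subseteq e}(-1)^{|S|}f\big((U\setminus e)\cup S\big).
\]
By inclusion--exclusion, $\alpha_{U,e}(\phi)$ is the total weight of the matchings that cover $U\setminus e$ and avoid every vertex of $e$. Removing the edge that covers a given $v\in U$ therefore shows that $\phi(U)=\zeta\sum_{e\ni v}T_e\,\alpha_{U,e}(\phi)$.

We average this identity over $v\in U$. Define a linear operator $\mA$ by $(\mA f)(\emptyset)=0$ and
\[
(\mA f)(U)=\frac1{|U|}\sum_{v\in U}\sum_{e\ni v}T_e\,\alpha_{U,e}(f)\qquad(U\ne\emptyset).
\]
Let $\delta$ be the indicator function of the empty set. The formal power series $\Phi=\phi/\mM$ satisfies $\Phi=\delta+\zeta\mA\Phi$, and so
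\begin{equation}\label{eq:series}
\Phi=\sum_{k\ge0}\zeta^k\mA^k\delta .
\end{equation}

\begin{lemma}\label{lem:contract}
The submatrix $\mA_{\mU}$ of $\mA$ with rows and columns in $\mU$ satisfies $\|\mA_{\mU}\|_q\le1/100$. Moreover, $\|\mA\delta\|_q\le\lambda^{3/4}$.
\end{lemma}

\begin{proof}
Our choice of parameters gives
\begin{equation}\label{eq:qchoice}
(3m)^{3/q}\le e^{5q}=\lambda^{-1/4}.
\end{equation}
Call a matrix $N$ indexed by $\mU$ \emph{local} if $N(U,U')=0$ whenever $|U\triangle U'|>3$. A column of a local matrix has at most $(3m)^3$ non-zero entries, each of absolute value at most $\|N\|_\infty$. By~\eqref{eq:RT} and~\eqref{eq:qchoice},
\begin{equation}\label{eq:local}
\|N\|_q\le\lambda^{-1/4}\|N\|_\infty\qquad\text{for local }N.
\end{equation}

We abbreviate $U\setminus\{v\}$ to $U-v$ and $U\cup\{u\}$ to $U+u$. For $v\in U\cap e$ set
\[
\beta_{U,v,e}(f)=f(U-v)-f(U)-\sum_{u\in e\setminus U}f(U-v+u).
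\]
When $e\cap U=\{v\}$, these are exactly the terms of $\alpha_{U,e}(f)$ with $|S|\le1$. We decompose $\mA=\mA_1+\mA_2+\mA_3+\mA_4$, where for $U\ne\emptyset$
\begin{align*}
(\mA_1f)(U)&=\frac1{|U|}\sum_{v\in U}r_v\big(f(U-v)-f(U)\big),\\
(\mA_2f)(U)&=-\frac1{|U|}\sum_{v\in U}\sum_{u\notin U}B_{vu}\,f(U-v+u),\\
(\mA_3f)(U)&=\frac1{|U|}\sum_{v\in U}\ \sum_{e:\,e\cap U=\{v\}}T_e\sum_{S\subseteq e,\ |S|\ge2}(-1)^{|S|}f\big((U-v)\cup S\big),\\
(\mA_4f)(U)&=\frac1{|U|}\sum_{v\in U}\ \sum_{e\ni v:\,|e\cap U|\ge2}T_e\big(\alpha_{U,e}(f)-\beta_{U,v,e}(f)\big).
\end{align*}
Indeed, $\mA_1+\mA_2$ is the operator obtained from $\mA$ on replacing every $\alpha_{U,e}$ by $\beta_{U,v,e}$. Below, all four matrices are restricted to $\mU$.

\emph{The matrices $\mA_1$ and $\mA_4$.} Both are local, and $\|\mA_1\|_\infty\le2\lambda$. In $\mA_4$ each edge occurs with at most three vertices $v$, and each time it contributes at most eleven values of $f$. So $\|\mA_4\|_\infty\le99\eta$ by~\eqref{eq:sparse}. Now~\eqref{eq:local} gives
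\[
\|\mA_1\|_q+\|\mA_4\|_q\le2\lambda^{3/4}+99\lambda^{1/4}=o(1).
\]

\emph{The matrix $\mA_2$.} By~\eqref{eq:abs} we have $\|\mA_2\|_\infty\le6$. This matrix preserves the size of a set. Let $f,g$ be supported on sets of size $s\ge1$. For $|W|=s-1$ define vectors $f_W,g_W$ on $V$ by $f_W(v)=f(W+v)$ and $g_W(v)=g(W+v)$ for $v\notin W$, and by zero on $W$. Since $B$ has zero diagonal,
\[
|\langle f,\mA_2g\rangle|=\frac1s\Big|\sum_W\langle f_W,Bg_W\rangle\Big|\le\frac\lambda s\sum_W\|f_W\|_2\|g_W\|_2\le\lambda\|f\|_2\|g\|_2 .
\]
The last step uses the Cauchy--Schwarz inequality and $\sum_W\|f_W\|_2^2=s\|f\|_2^2$. Hence $\|\mA_2\|_2\le\lambda$, and~\eqref{eq:RT} gives $\|\mA_2\|_q\le6\lambda^{2/q}=6e^{-40}$.

\emph{The matrix $\mA_3$.} By~\eqref{eq:abs} we have $\|\mA_3\|_\infty\le12$. Consider a non-zero column $U'\in\mU$. A term in this column is determined by an edge $e$ with $|e\cap U'|\ge2$ and a vertex $v\in e$, because $S=e\cap U'$ and $U=(U'\setminus e)+v$. We have $|U|\ge\max(1,|U'|-2)\ge|U'|/3$. By~\eqref{eq:sparse}, the absolute column sum is at most
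\[
\frac{3}{|U'|}\cdot3\cdot3\eta|U'|=27\eta .
\]
Thus $\|\mA_3\|_q\le27\eta^{1/q}=27e^{-10}<1/500$.

Adding these estimates proves the first claim. For the second, note that $(\mA\delta)(U)=\sum_{e\supseteq U}T_e$ for $U\ne\emptyset$. This vanishes for $|U|>3$. Each non-zero value is of the form $r_v$, $B_{uv}$ or $T_e$, and so has absolute value at most $\lambda$. There are at most $(3m)^3$ of them, and~\eqref{eq:qchoice} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:log}
Write $\log\mM(\zeta)=\sum_{k\ge1}c_k\zeta^k$ as a formal power series. The $c_k$ are real, and $|c_k|\le100^{1-k}\lambda^{3/4}m$ for $1\le k\le J$.
\end{lemma}

\begin{proof}
They are real because $\mM$ has real coefficients and $\mM(0)=1$. A matching $F$ covers exactly $|F|$ vertices of $V_1$, so $\zeta\mM'(\zeta)=\sum_{v\in V_1}\phi(\{v\})$. Dividing by $\mM$ and using~\eqref{eq:series}, we obtain
\[
kc_k=\sum_{v\in V_1}(\mA^k\delta)(\{v\}).
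\]
The function $\mA^k\delta$ is supported on sets of size at most $3k$. For $k\le J$ it therefore equals $\mA_{\mU}^{k-1}\mA\delta$. By Lemma~\ref{lem:contract}, each of its values is at most $100^{1-k}\lambda^{3/4}$ in absolute value.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:major}}
Let $P(\zeta)=\sum_{k=1}^Jc_k\zeta^k$. By Lemma~\ref{lem:log}, $|P(\zeta)|\le\Delta$ for all complex $\zeta$ with $|\zeta|\le50$. Cauchy's estimate shows that the $j$th Taylor coefficient of $e^{P}$ is at most $e^\Delta50^{-j}$ in absolute value. For $j\le J$ this coefficient is $M_j$. Hence the truncation $\mM_J(\zeta)=\sum_{j\le J}M_j\zeta^j$ satisfies
\begin{align}
|\mM_J(\zeta)-e^{P(\zeta)}|&\le e^\Delta10^{-J}&&\text{for }0\le\zeta\le4,\label{eq:near}\\
|\mM_J(\zeta)|&\le2e^\Delta\zeta^J\le2e^\Delta4^{-J}\zeta^{2J}&&\text{for }\zeta>4.\label{eq:far}
\end{align}

Let $\Gamma,\Gamma'$ be independent random variables with density $x^me^{-x}/m!$ on $(0,\infty)$, and put $\Xi=m^2/(\Gamma\Gamma')$. For $0\le j\le m$ we have $\E\,\Gamma^{-j}=1/(m)_j$, so that $\E\,\Xi^j=(m^j/(m)_j)^2$. It follows that
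\[
\fS=\E\,\mM_J(\Xi),\qquad\E\,\Xi=1,\qquad\E\,\Xi^{2J}\le(1-2\eta)^{-4J}\le(4/3)^J.
\]
Together with~\eqref{eq:near} and~\eqref{eq:far}, this gives
\[
\Big|\fS-\E\big(e^{P(\Xi)}\mathbf 1[\Xi\le4]\big)\Big|\le3e^\Delta3^{-J}=o(e^{-\Delta}).
\]
When $\Xi\le4$, the number $P(\Xi)$ is real and lies in $[-\Delta,\Delta]$. By Markov's inequality this event has probability at least $3/4$. The proposition follows. \qed

\section{Sparse random triples}\label{sec:sparse}

We still assume~\eqref{eq:range}. Let $R=(R_1,R_2,R_3)$ consist of independent uniformly random $m$-subsets of $G$, and put $s=\lambda^3d$.

\begin{lemma}\label{lem:quasi}
With probability at least $1-n^{-6}$, both of the following hold.
\begin{itemize}
\item[(a)] Every $g\in G$ equals $xy$ for at least $d/2$ pairs $(x,y)\in R_1\times R_2$.
\item[(b)] Every triple of size $m$ within distance $s$ of $R$ is quasirandom.
\end{itemize}
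\end{lemma}

\begin{proof}
Fix $g\in G$ and one of the three positions in $xyz=1$. Count the solutions that have $g$ in this position and take their other two variables from the corresponding sets $R_j$. Given one of these two sets, the count is hypergeometric with mean $d$. By~\eqref{eq:chernoff}, it differs from $d$ by more than $\lambda^2d$ with probability at most $2e^{-\lambda^4d/3}$.

Next fix $R_1$ and $R_2$. Let $Q_g$ be the matrix on $R_1\times R_2$ with entries $\mathbf 1[xyg=1]$. It has at most one $1$ in each row and each column. The sum $\sum_gQ_g$ is the all-ones matrix $E$, and
\[
\sum_gQ_gQ_g^T=mI,\qquad\sum_gQ_g^TQ_g=mI .
\]
Let $\xi_g$ be independent Bernoulli variables with mean $m/n$, and apply~\eqref{eq:bernstein} to the matrices $(\xi_g-m/n)Q_g$ with $v=d$ and $t=\lambda^2d$. The event $\sum_g\xi_g=m$ has probability at least $1/(n+1)$, because $m$ is the mode. Conditioning on it, we find that
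\begin{equation}\label{eq:spectral}
\Big\|\sum_{g\in R_3}Q_g-\frac mnE\Big\|_2\le\lambda^2d
\end{equation}
fails with probability at most $2m(n+1)e^{-\lambda^4d/3}$. The same argument applies to the other two pairs of classes.

Since $\lambda^4d\ge1/\lambda$, all of these estimates hold together with probability at least $1-n^{-6}$. Assume that they do. Then (a) is immediate.

Let $(X,Y,Z)$ have size $m$ and lie within distance $s$ of $R$. Adding or removing one element changes each of the counts above by at most one. So all degrees in $H$ are within $(\lambda^2+\lambda^3)d$ of $d$, and $|r_v|\le\lambda$ for all $v$.

The block of $dB$ on $X\times Y$ has entries $\mathbf 1[(xy)^{-1}\in Z]-m/n$. Its restriction to $(X\cap R_1)\times(Y\cap R_2)$ is a submatrix of the matrix in~\eqref{eq:spectral}, modified by at most $s$ terms $\pm Q_g$. This part has norm at most $\lambda^2d+s$. The remaining entries lie in at most $s$ rows and columns. Each of these has squared Euclidean norm at most $2d+m^3/n^2\le3d$, so they form a matrix of norm at most $\sqrt{3sd}$.

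The block therefore has norm at most $2\lambda^{3/2}d$. The same holds for the other two pairs of classes, and so $\|B\|_2\le6\lambda^{3/2}\le\lambda$.
\end{proof}

\begin{proposition}\label{prop:sparse}
With probability at least $1-n^{-5}$, property \emph{(a)} of Lemma~\ref{lem:quasi} holds and the following is true. Every triple of size $m$ that lies within distance $\lambda^3d$ of $R$ and satisfies the Hall--Paige condition has between
\[
\frac14e^{-\Delta}\,\frac{m!^2}{n^m}\qquad\text{and}\qquad3ne^{\Delta}\,\frac{m!^2}{n^m}
\]
transversals. In particular, it has at least one.
\end{proposition}

\begin{proof}
Call $\bv\in G^{3m}$ \emph{bad} if $|L_{\min}(\bv)|>e^{-\eta m/10}$. By Proposition~\ref{prop:minor} and Markov's inequality, the proportion of bad vectors is at most $e^{-2\eta m/15}$. A given vector is within Hamming distance $s$ of at most $(3mn)^s\le e^{\lambda m}$ vectors.

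A random listing of $R$ is a uniform vector of $G^{3m}$, conditioned on having no repeated entry inside any of its three blocks. The event on which we condition has probability at least $e^{-3m^2/n}\ge e^{-6\lambda m}$. So the listing is within Hamming distance $s$ of a bad vector with probability at most
\[
\exp(-2\eta m/15+7\lambda m)\le n^{-6}.
\]

Suppose that this does not happen and that the conclusions of Lemma~\ref{lem:quasi} hold. A triple as in the statement has a listing $\bv$ that differs from the listing of $R$ in at most $s$ places. This listing is not bad, so $|L_{\min}(\bv)|\le e^{-\eta m/10}=o(e^{-\Delta})$. The triple is also quasirandom. Lemma~\ref{lem:split} and Proposition~\ref{prop:major} now give $\frac14e^{-\Delta}\le L(\bv)\le3ne^\Delta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:robust}}\label{sec:robust}

We cut the triple into pieces to which Proposition~\ref{prop:sparse} applies. Put
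\[
d=m^2/n\ge\lambda^{-8},\qquad s=\lambda^8d,\qquad k=\lceil1/\lambda\rceil .
\]
Take three independent uniformly random orderings of $G$. Let $R^{(\ell)}$ be the triple of their initial segments of length $\ell$, so that we may take $(R_1,R_2,R_3)=R^{(m)}$.

Consider an integer $\ell\le n$ with $|\ell-m|\le s$. Since $s\le\lambda^8m$, we have $\ell=(1+o(1))m$. Cut each of the three segments into $k$ consecutive blocks of sizes $m_1,\dots,m_k\in\{\lfloor\ell/k\rfloor,\lceil\ell/k\rceil\}$, using the same sizes each time. This splits $R^{(\ell)}$ into triples $R^{(\ell,1)},\dots,R^{(\ell,k)}$. The $i$th of them consists of three independent uniformly random $m_i$-sets. We have
\[
m_i=(1+o(1))\lambda m\le2\lambda n,\qquad d_i:=m_i^2/n=(1+o(1))\lambda^2d\ge\lambda^{-5},
\]
so~\eqref{eq:range} holds for each piece. With probability at least $1-kn\cdot n^{-5}\ge1-n^{-2}$, the conclusion of Proposition~\ref{prop:sparse} holds for all the triples $R^{(\ell,i)}$. We assume that it does.

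Let $(X,Y,Z)$ be a triple of size $\ell$ that is within distance $s$ of $R^{(m)}$ and satisfies~\eqref{eq:HP}. Then $3|\ell-m|\le s$, so it is within distance $2s$ of $R^{(\ell)}$. In each class, replace the elements of $R^{(\ell)}$ that are missing from the triple by the new elements, one for one. This partitions $(X,Y,Z)$ into triples $(X_i,Y_i,Z_i)$ of size $m_i$, each within distance $2s$ of $R^{(\ell,i)}$.

We now adjust the pieces $i=1,\dots,k-1$ in turn so that they satisfy~\eqref{eq:HP}. Pick any $x_0\in X_i$ and $y_0\in Y_i$. There is a $g\in G$ such that the $i$th piece satisfies~\eqref{eq:HP} once $x_0,y_0$ are replaced by any $x,y$ with $xy=g$. By property (a), the first two sets of $R^{(\ell,k)}$ provide at least $d_k/2$ such pairs, no two of which share a coordinate. At most $2s+2k<d_k/2$ elements of those two sets are absent from the current $k$th piece. So some such pair lies in $X_k\times Y_k$, and we exchange it with $(x_0,y_0)$.

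At the end, the first $k-1$ pieces satisfy~\eqref{eq:HP}. The whole triple satisfies it too, and hence so does the last piece. The distance from the $i$th piece to $R^{(\ell,i)}$ is at most
\[
2s+4k\le2\lambda^8d+8\lambda^7d\le\lambda^3d_i .
\]
By Proposition~\ref{prop:sparse} every piece has a transversal. Their union is a transversal of $(X,Y,Z)$. \qed

\medskip

The same coupling gives the statement in the binomial model of~\cite{MP}. Let $p^2n\ge2\omega$, and realize three independent $p$-random sets as initial segments of binomial lengths. With probability tending to $1$, these lengths are $(1+o(1))pn$. A triple of size $\ell$ within distance $p^2n/(4\omega)$ of the three sets then has $\ell=(1+o(1))pn$ and lies within distance $\ell^2/(\omega n)$ of $R^{(\ell)}$. It remains to apply Theorem~\ref{thm:robust} with a union bound over $\ell$. We have preferred fixed sizes because, for small $p$, the sizes of binomial sets differ by more than the distance allowed.

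\section{Proof of Theorems~\ref{thm:threshold} and~\ref{thm:count}}\label{sec:threshold}

Let $X,Y,Z$ be independent uniformly random $m$-subsets of $G$, with $m\le n/4$. Expose all their elements except for one element $y$ of $Y$ and one element $z$ of $Z$. There is then an $h\in G$ such that $yz=h$ implies~\eqref{eq:HP}. At least $n-2m\ge n/2$ of the at most $n^2$ possible pairs $(y,z)$ solve this equation. Hence~\eqref{eq:HP} has probability at least $1/(2n)$, and conditioning on it multiplies the probability of any event by at most $2n$.

\subsection{The 0-statement.}
If there is a transversal, then $Z\subseteq(XY)^{-1}$. For $m\le\sqrt{n/2}$ this set has at most $n/2$ elements, so the inclusion has probability at most $2^{-m}$. After conditioning, the probability is at most $2n\,2^{-m}$. This tends to $0$ for $m\ge\log^2n$.

\subsection{The 1-statement.}
By Theorem~\ref{thm:robust}, the probability that $(X,Y,Z)$ satisfies~\eqref{eq:HP} and has no transversal is at most $n^{-2}$. After conditioning it is at most $2/n$. This completes the proof of Theorem~\ref{thm:threshold}. \qed

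\subsection{The number of transversals.}
Under the hypotheses of Theorem~\ref{thm:count}, condition~\eqref{eq:range} holds. After conditioning, the bounds of Proposition~\ref{prop:sparse} hold for $(X,Y,Z)$ with probability at least $1-2n^{-4}$. Since $\Delta+\log n=o(m)$, the theorem follows from Stirling's formula. \qed

\section{Related questions}\label{sec:related}

We expect that the last obstruction to disappear is an element that lies in no solution. If $m^2/n=\log m+c$, a Poisson heuristic suggests that the number of such elements has mean $3e^{-c}$. We conjecture that the probability in Theorem~\ref{thm:threshold} then tends to $\exp(-3e^{-c})$. This would place a sharp threshold at $m\sim\sqrt{(n\log n)/2}$.

The loss in our argument comes from Lemma~\ref{lem:contract}. The exponent $q$ must be large enough for $\lambda$ to compensate for $m^{3/q}$, and small enough for $\lambda^{1/q}$ to be small. Together these requirements force $\log(1/\lambda)$ to be of order at least $\sqrt{\log m}$. Reaching a polylogarithmic number of solutions per element seems to require more of the randomness of the triple than its degrees and eigenvalues.

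One can also ask for a spanning version of~\cite{RSZ} for an arbitrary admissible system: when can random sets be partitioned into its solutions? For systems with several equations, such as $4$-term arithmetic progressions, the rank of a compounded system is no longer determined by its connected components. The minor arcs would then need a different treatment.

\end{document}
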